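# Converses to the rosiness of bounded PRC fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Onshuus proved that bounded pseudo real closed (PRC) fields are superrosy. We prove three converses. Every infinite superrosy field has the absolute Galois group of a bounded PRC field. Its nontrivial valuations have algebraically closed or real closed henselizations. If it is NIP, then it is itself algebraically closed or real closed, as conjectured by Ealy, Krupiński and Pillay. The method also proves Shelah's conjecture and the henselianity conjecture for bounded NIP fields.

## 1. Introduction

A field is *bounded* if it has finitely many separable extensions of each degree, that is, if its absolute Galois group is *small*. We count PAC fields as PRC. "Definable" allows parameters.

### Previous results

Onshuus [On] proved that bounded perfect PRC fields are superrosy. The PAC case goes back to Hrushovski [Hr]; see also [Mo2]. Montenegro [Mo1] showed that unbounded PRC fields are not rosy, so the theorem is sharp among PRC fields. Krupiński [Kr, Conjecture 3] conjectured that it is sharp among all fields: every infinite superrosy field should be bounded, perfect and PRC. To my knowledge, the best results in this direction are the following.

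* **Galois groups.** Large rosy fields are bounded (Kaplan–Matthews–Walsberg [KMW]). The absolute Galois group is projective for supersimple fields (Pillay–Scanlon–Wagner [PSW]) and for large simple fields (Pillay–Walsberg [PW]). The last two proofs depend on simplicity.
* **Valuations.** A nontrivial valuation on a superrosy field has divisible value group, and in positive characteristic it has algebraically closed residue field [Kr]. The same holds for perfect large rosy fields [KMW]. The residue field in characteristic zero was left open [Kr, Conjecture 5].
* **NIP fields.** Ealy, Krupiński and Pillay [EKP] conjectured that infinite superrosy NIP fields are algebraically closed or real closed. They treated the case of finitely satisfiable generics. Johnson proved Shelah's conjecture on NIP fields in finite dp-rank [J2], and the henselianity conjecture in finite dp-rank and in positive characteristic [J1, J2]. For bounded NIP fields, Dupont, Hasson and Kuhlmann [DHK] obtained a definable valuation under an extra hypothesis.

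### New results

Write $\wp(x)=x^p-x$ in characteristic $p>0$. Consider the following condition on a field $K$.

> **(B)** For every finite separable $L/K$, the group $L^\times/L^{\times n}$ is finite for all $n$ invertible in $K$, and in positive characteristic $L/\wp(L)$ is finite.

Bounded fields satisfy (B) [Se, III.4].

**Theorem A.** *Let $K$ be an infinite field that is superrosy, or large and rosy. More generally, let $K$ be any infinite field satisfying (B) in which no nontrivial valuation is definable in the language of rings. Then:*

1. *The henselization of every nontrivial valuation on $K$ is separably closed or real closed.*
2. *The absolute Galois group of $K(\sqrt{-1})$ has cohomological dimension at most $1$. Hence $K$ has the absolute Galois group of a PRC field. If $K$ is perfect, a homogeneous space under a connected linear $K$-group has a $K$-point whenever it has a point over every real closure of $K$.*
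3. *Let $T\le K^\times$ have finite index invertible in $K$. The relation $x-y\in T$ is NIP if and only if $T$ contains every element of $K^\times$ that is positive in all orderings of $K$.*
4. *If $K$ is NIP, then $K$ is separably closed or real closed.*

Parts (1) and (4) prove Conjectures 5 and 4 of [Kr], respectively. Onshuus's theorem now becomes one direction of each of two classifications.

**Corollary.**

1. *A profinite group is the absolute Galois group of an infinite superrosy field if and only if it is small and real projective.*
2. *For an infinite NIP field in the language of rings, the following are equivalent: it is superrosy; it is bounded, perfect and PRC; it is algebraically closed or real closed.*

Without rosiness, we obtain the henselianity conjecture and Shelah's conjecture for bounded fields.

**Theorem B.** *Let $K$ be an infinite field satisfying (B).*

1. *If $v$ is a valuation such that $(K,v)$ is NIP, then $v$ is henselian.*
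2. *If $K$ is NIP, then $K$ is separably closed, is real closed, or has a nontrivial definable henselian valuation.*

The main tool is a construction of valuations. A *Steinberg symbol* is a bimultiplicative map $s$ from $K^\times\times K^\times$ to an additive abelian group such that $s(x,1-x)=0$ for $x\ne0,1$. Such a map is antisymmetric. Its *radical* is $\{x:s(x,y)=0\text{ for all }y\}$.

**Theorem C.** *Let $K$ be an infinite field and $T$ a proper subgroup of finite index in $K^\times$. Suppose that $T$ is the radical of a Steinberg symbol, or that the relation $x-y\in T$ is NIP. Let $(M,T_M)$ be a $|K|^+$-saturated elementary extension of $(K,T)$. Then $T_M$ is open in the topology generated by finitely many nontrivial valuations on $M$.*

I do not prove that every infinite superrosy field is PRC. That conjecture remains open for fields with the independence property.

### Sources of ideas

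The topology generated by translates of multiplicative cosets was studied in [Ko] and [DHK]. Lemma 4.1 adapts the Ramsey argument of Bergelson–Shapiro [BS] and Turnwald [Tu]. The use of infinitesimals, the criterion in Lemma 4.2, and the final root-of-unity argument in §6 follow ideas from Johnson's work on dp-finite fields. Step 2 in §4.2 is modelled on Namioka-type theorems on joint continuity. An additive stabilizer like the one in Proposition 3.2 is used for ordered fields in [KMW, §3].

## 2. Standard facts

**(F1)** Two nontrivial valuations induce the same topology if and only if they are dependent. If $v_1,\dots,v_r$ are pairwise independent nontrivial valuations on $K$, then $K$ is dense in $\prod_j(K,v_j)$. This is the *approximation theorem*. See [EP, §§2.3–2.4].

**(F2)** If $F$ is not separably closed, some finite separable $E/F$ has $E^\times\ne E^{\times p}$ for a prime $p\neq\operatorname{char}F$, or has positive characteristic and $\wp(E)\ne E$. If $F(\sqrt{-1})$ is separably closed, then $F$ is separably closed or real closed. These follow from Kummer and Artin–Schreier theory.

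**(F3)** Rosy fields have no nontrivial definable valuation. Superrosy fields are perfect and satisfy (B). For these facts see [Kr]. Large rosy fields are bounded [KMW]. Thus the general hypothesis of Theorem A covers the two special ones.

**(F4)** Suppose the absolute Galois group of $K(\sqrt{-1})$ has cohomological dimension at most $1$. Then that of $K$ is real projective [Ha]. If $K$ is also perfect, it satisfies the Hasse principle stated in Theorem A(2) [Sch]. The real projective groups are exactly the absolute Galois groups of PRC fields [HJ].

**(F5)** If $E$ is an infinite NIP field of positive characteristic, then $\wp(E)=E$ [KSW].

We also use the Hales–Jewett theorem and the Sauer–Shelah lemma.

## 3. Open subgroups define valuations

In this section $v$ is a nontrivial valuation on a field $K$, with valuation ring $O$. It need not be definable. "Open" refers to the $v$-topology. A set is *$v$-bounded* if it lies in $bO$ for some $b\in K$.

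**Proposition 3.1.** *If $A\neq K$ is an open additive subgroup, then $(K,+,\cdot,A)$ defines a nontrivial valuation ring.*

*Proof.* For any proper open additive subgroup $A$, define the additive group
$$A^\dagger=\{x\in K: x/y\in A\text{ for all }y\in K\setminus A\}.$$

*The group $A^\dagger$ is open and $v$-bounded.* Choose $c\neq0$ with $cO\subseteq A$. If $y\notin A$, then $v(c/y)>0$. Hence $c^2O\subseteq A^\dagger$.

Now fix $y\notin A$ and let $x\in A^\dagger$. The set $y+cO$ is disjoint from $A$. Its set of inverses is $y^{-1}+cy^{-2}O$, because $1+(c/y)O$ is a group. Multiplying by $x$ and subtracting $x/y$ gives $xcy^{-2}O\subseteq A$. Since $y\notin A$, we get $x\in y^3c^{-1}O$.

*For $w\neq0$ we have*
$$xw,\ x/w\in A^\dagger\ \Longrightarrow\ x\in A^\dagger. \tag{1}$$
This is clear if $w=-1$. Otherwise let $y\notin A$. Since
$$y=\frac{y}{1+w}+\frac{y}{1+w^{-1}},$$
we may assume by symmetry that $y/(1+w)\notin A$. Then both $(x/w)(1+w)/y$ and $(x/w)/y$ lie in $A$. So does their difference $x/y$. This proves (1).

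For an additive subgroup $N$, let $(N:N)$ be the ring $\{x:xN\subseteq N\}$. If $aO\subseteq N\subseteq bO$ with $a\ne0$, then $(a/b)O\subseteq(N:N)\subseteq(b/a)O$. Therefore
$$S=(A^\dagger:A^\dagger)\qquad\text{and}\qquad O'=(S^\dagger:S^\dagger)$$
are definable, open and $v$-bounded subrings. In particular they are proper.

Applying (1) to $xn$, with $n\in A^\dagger$ and $w=x$, shows that $x^2\in S$ implies $x\in S$.

Clearly $S\subseteq O'$. Let $y\notin S$. For $n\in S^\dagger$ and $z\notin S$ we have $y^2,z^2\notin S$, so
$$\Big(\frac n{yz}\Big)^2=\frac n{y^2}\cdot\frac n{z^2}\in S.$$
Thus $n/(yz)\in S$ for all $z\notin S$, which means that $n/y\in S^\dagger$. Hence $1/y\in O'$. So $O'$ is a valuation ring. ∎

**Proposition 3.2.** *Let $T\ne K^\times$ be an open multiplicative subgroup which is not the set of positive elements of an ordering. Then $(K,+,\cdot,T)$ defines a nontrivial valuation ring.*

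*Proof.* We first find a nonempty finite $F\subseteq K$ such that, for each $c\in F$, the differences $c-c'$ with $c'\in F\setminus\{c\}$ meet at least two cosets of $T$.

If there is $b\in K^\times\setminus(T\cup-T)$, take $F=\{0,1,b,1+b\}$. Otherwise $K^\times$ is the disjoint union of $T$ and $-T$. Since $T$ does not define an ordering, there are $s,t\in T$ with $s+t\in-T$. Take $F=\{0,s,s+t\}$.

Put
$$W=\{x\in K\setminus F:\ (x-c)T\text{ is the same for all }c\in F\}.$$
Choose a nonzero proper ideal $I$ of $O$ with $1+I\subseteq T$. Every $x$ of sufficiently negative value lies in $W$. So $\emptyset\ne W\ne K$.

Choose $d\ne0$ with $dO\subseteq(c-c')I$ for all distinct $c,c'\in F$. If $x\in c+dO$ with $c\in F$, then $(x-c')T=(c-c')T$ for all $c'\in F\setminus\{c\}$, so $x\notin W$.

Consequently, if $x\in W$ and $\varepsilon\in dI$, then $\varepsilon/(x-c)\in I$ for all $c\in F$. Hence $x+\varepsilon\in W$. The definable additive group $\{a:a+W=W\}$ is therefore open and proper. Apply Proposition 3.1. ∎

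## 4. Constructing valuations

For Theorem B we need a slightly more general setting than that of Theorem C.

Let $K$ be infinite. Let $v_1,\dots,v_r$, where $r\ge0$, be pairwise independent nontrivial valuations on $K$. Let $\mathfrak m$ be the intersection of their maximal ideals, with $\mathfrak m=K$ if $r=0$. Put
$$H=(1+\mathfrak m)\setminus\{0\}.$$
Let $T\ne K^\times$ be a subgroup of finite index in the group $H$. Theorem C concerns the case $r=0$, where $H=K^\times$.

Let $M$ be a $|K|^+$-saturated elementary extension of $(K,T,v_1,\dots,v_r)$. Write $X_M$ for the interpretation in $M$ of a definable set $X$. Every coset of $T_M$ in $H_M$ meets $K$. Define
$$J=\{\varepsilon\in M:\ 1+c\varepsilon\in T_M\text{ for all }c\in K\}.$$
Then $KJ=J$, $J\subseteq\mathfrak m_M$ and $1\notin J$.

**Lemma 4.1.** $J\ne\{0\}$.

*Proof.* By saturation it suffices, given a finite $C\subseteq K$ containing $0$ and $1$, to find $\varepsilon\in K^\times$ with $1+C\varepsilon\subseteq T$.

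Colour $x\in\mathfrak m$ by the set $(1+x)T$. There are finitely many colours. Choose $N$ by the Hales–Jewett theorem, so that every colouring of $C^N$ with this many colours has a monochromatic combinatorial line.

The additive group $\{e:Ce\subseteq\mathfrak m\}$ is infinite, by approximation if $r>0$. Choose $e_1,\dots,e_N$ in it with no nonempty subsum equal to $0$. Give $w\in C^N$ the colour of $\sum w_ie_i$.

A monochromatic line gives $x\in\mathfrak m$ and $e\neq0$ such that $(1+x+ce)T$ is independent of $c\in C$. Comparing $c=0$ with $c=1$ shows that $1+x\neq0$. Take $\varepsilon=e/(1+x)$. ∎

Whenever $J+J\subseteq J$, we put
$$R=\{x\in M:xJ\subseteq J\}=\{x\in M:1+xJ\subseteq T_M\}.$$
This is a $K$-subalgebra of $M$. It is proper, since $J\ne\{0\}$ and $1\notin J$. For $x\in M\setminus K$, define the *spectrum*
$$\operatorname{sp}(x)=\{a\in K:\ 1/(x-a)\notin R\}.$$
We will use the following observation:
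$$a\in\operatorname{sp}(x)\ \Longrightarrow\ \frac{x-a'}{x-a}\in M^\times\setminus T_M\ \text{ for some }a'\in a+J. \tag{2}$$
Indeed, some $\varepsilon\in J$ has $1-\varepsilon/(x-a)\notin T_M$. If $x\ne a+\varepsilon$, take $a'=a+\varepsilon$. Otherwise take $a'=a+(1-u)\varepsilon$ with $u\in K^\times\setminus T$.

**Lemma 4.2.** *Suppose that $J+J\subseteq J$, and that there is an integer $n$ with $|\operatorname{sp}(x)|\le n$ for all $x\in M\setminus K$. Then $T_M$ is open in the topology generated by finitely many nontrivial valuations on $M$.*

*Proof.* Suppose $P_1,\dots,P_m$ are distinct maximal ideals of $R$, with $m\ge2$. Choose distinct $b_1,\dots,b_m\in K$. The Chinese remainder theorem gives $x\in R$ with $x-b_i\in P_i$ for all $i$. Then $x\notin K$ and every $b_i$ lies in $\operatorname{sp}(x)$. So $m\le n$, and $R$ has finitely many maximal ideals.

Let $P$ be one of them, and let $x\in M\setminus K$. Choose $b\in K$ with $z=1/(x-b)\in R$. Then $x=(1+bz)/z$, and $z$ and $1+bz$ cannot both lie in $P$. So $x\in R_P$ or $1/x\in R_P$. As $K\subseteq R$, this shows that $R_P$ is a valuation ring of $M$.

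Thus $R=\bigcap_PR_P\neq M$ is a finite intersection of nontrivial valuation rings. For nonzero $\varepsilon\in J$, the group $T_M$ contains $1+\varepsilon R$, which is a neighbourhood of $1$ in the topology they generate. ∎

We now verify the hypotheses of Lemma 4.2 in the two cases of Theorem C.

### 4.1. Steinberg symbols

**Proposition 4.3.** *Suppose that $r=0$ and that $T$ is the radical of a Steinberg symbol $s$. Then $J+J\subseteq J$, and $|\operatorname{sp}(x)|<[K^\times:T]$ for all $x\in M\setminus K$.*

*Proof.* Extend $s$ to $M$ through the isomorphism $K^\times/T\cong M^\times/T_M$. By elementarity, the same pairs of cosets are represented by pairs $(z,1-z)$ in $K$ and in $M$. So the extension is a Steinberg symbol, with radical $T_M$.

*Additivity.* Let $\varepsilon,\delta\in J$ and $u\in K\setminus\{0,1\}$. The elements
$$t=1+(1-u)\varepsilon,\qquad t'=1-\frac{1-u}{u}\,\delta$$
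lie in $T_M$, and
$$t-ut'=(1-u)(1+\varepsilon+\delta).$$
Taking $u\notin T$ shows that $1+\varepsilon+\delta\neq0$. For arbitrary $u\in K\setminus\{0,1\}$, the element $z=ut'/t$ is therefore different from $0$ and $1$, and
$$0=s(z,1-z)=s\big(u,(1-u)(1+\varepsilon+\delta)\big)=s(u,1+\varepsilon+\delta).$$
Every coset of $T_M$ meets $K$, so $1+\varepsilon+\delta$ lies in the radical $T_M$. Applying this to $c\varepsilon$ and $c\delta$ for all $c\in K$ gives $\varepsilon+\delta\in J$.

*Spectra.* Let $x\in M\setminus K$. For each $a\in\operatorname{sp}(x)$, choose $a'$ as in (2) and put $u_a=(x-a')/(x-a)\in M^\times\setminus T_M$.

For $b\in K\setminus\{a\}$ we have $b-a'\in(b-a)T_M$. Put
$$z=\frac{x-a}{b-a},\qquad z'=\frac{x-a'}{b-a'}.$$
Modulo $T_M$ we have $z'\equiv u_az$ and $1-z'\equiv1-z=(b-x)/(b-a)$. Subtracting the Steinberg relations for $z$ and $z'$ gives
$$s(u_a,b-x)=s(u_a,b-a)\qquad(b\in K\setminus\{a\}). \tag{3}$$

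Suppose that $a_1\ne a_2$ lie in $\operatorname{sp}(x)$ and $u_{a_1}\equiv u_{a_2}$ modulo $T_M$. By (3),
$$s\Big(u_{a_1},\frac{b-a_1}{b-a_2}\Big)=0\qquad(b\in K\setminus\{a_1,a_2\}).$$
The fraction takes every value in $K\setminus\{0,1\}$. So $u_{a_1}$ lies in the radical, a contradiction.

Thus $a\mapsto u_aT_M$ injects $\operatorname{sp}(x)$ into the set of nontrivial cosets of $T_M$. ∎

### 4.2. NIP subgroups

**Proposition 4.4.** *Let $r\geq0$, and suppose that the relation $x-y\in T$ is NIP. Then the hypotheses of Lemma 4.2 hold.*

*Proof.* Call a subset of $K$ *basic* if it is nonempty and is a finite intersection of sets $a+bT$, with $a\in K$ and $b\in K^\times$. The definition of $J$ gives
$$X\text{ basic},\ a\in X\ \Longrightarrow\ a+J\subseteq X_M. \tag{4}$$
Say that $y\in K$ *splits* $X$ if $X-y$ meets at least two cosets of $T$ in $H$. For $y\in M$, use the same definition with $X_M$, $T_M$ and $H_M$.

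**Step 1. There are basic sets $X_1,\dots,X_N\subseteq T$ such that no $y\in M$ splits all of them.**

By elementarity it suffices to consider $y\in K$. Suppose that every finite family of basic subsets of $T$ is split by a single element.

Inductively we obtain $y_1,\dots,y_n$ and $2^n$ basic subsets of $T$ on which the map
$$x\mapsto\big((x-y_i)T\big)_{i\le n}$$
takes distinct constant values in $(H/T)^n$. For the inductive step, let $y_{n+1}$ split all $2^n$ sets. Then intersect each set with two different sets $y_{n+1}+hT$, $h\in H$, that it meets.

By scaling, the relations $x-y\in hT$ all have the same finite VC-dimension $d$. By Sauer–Shelah, for each $h$ there are at most $(n+1)^d$ sets of the form $\{i:x-y_i\in hT\}$. Hence $2^n\le(n+1)^{d[H:T]}$ for all $n$, which is impossible.

**Step 2. $J+J\subseteq J$.**

Choose a basic set $Y_0$ with $T-Y_0\subseteq H$. If $r=0$, take a nontrivial coset of $T$. If $r>0$, take $T-1$.

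If $y\in K$ splits $X_i$, as witnessed by $x,x'\in X_i$, then so does every element of the basic set
$$\big(x-(x-y)T\big)\cap\big(x'-(x'-y)T\big),$$
which contains $y$.

Suppose that, for each $i$, every basic subset of $Y_0$ contains an element splitting $X_i$. Then we can choose basic sets $Y_0\supseteq Y_1\supseteq\dots\supseteq Y_N$ such that all elements of $Y_i$ split $X_i$. This contradicts Step 1.

So there are $X=X_i$ and a basic set $Y\subseteq Y_0$ such that no element of $Y$ splits $X$. Fix $a\in X$ and $b\in Y$, and replace $Y$ by $Y\cap(a-(a-b)T)$. Since $X-Y\subseteq H$, we now have $X-Y\subseteq(a-b)T$. By elementarity and (4),
$$a-b+J-J\subseteq(a-b)T_M.$$
As $KJ=J$, this gives $J+J\subseteq J$.

So $R$ and the spectrum are defined. Fix $a_i\in X_i$ for $1\le i\le N$, and note that $a_i\neq0$.

**Step 3. No $y\in\mathfrak m_M\setminus K$ has $a_1,\dots,a_N\in\operatorname{sp}(y)$.**

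Suppose $y$ does. By (2) and (4), there are $a_i'\in(X_i)_M$ such that $a_i-y$ and $a_i'-y$ are nonzero and lie in different cosets of $T_M$. Both lie in $1+\mathfrak m_M$, hence in $H_M$. So $y$ splits every $X_i$, contrary to Step 1.

**Step 4. $|\operatorname{sp}(x)|<N+r$ for all $x\in M\setminus K$.**

We need two preliminary remarks. First, let $D$ be the $K$-algebra of those $w\in M$ such that, for each $j\le r$, we have $v_j(w)\ge v_j(c)$ for some $c\in K^\times$. If $r=0$, then $D=M$.

* Given finitely many $w\in D$, some $\eta\in K^\times$ has $\eta w\in\mathfrak m_M$ for all of them. This follows from approximation.
* For $x\in M\setminus K$, we have $1/(x-b)\in D$ for all but at most $r$ elements $b\in K$. Indeed, for each $j$, at most one $b$ has $v_j(x-b)$ greater than all of $v_j(K^\times)$.

Second, let $b\neq b_0$ be in $K$, and put $z=1/(x-b_0)$ and $\beta=1/(b-b_0)$. Then
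$$\frac1{z-\beta}=-(b-b_0)-\frac{(b-b_0)^2}{x-b},$$
and so
$$b\in\operatorname{sp}(x)\iff\beta\in\operatorname{sp}(z). \tag{5}$$

We claim that $\operatorname{sp}(x)\ne K$. Otherwise choose $b_0$ with $z=1/(x-b_0)\in D$, and $\eta\in K^\times$ with $\eta z\in\mathfrak m_M$. By (5), the set $\operatorname{sp}(\eta z)=\eta\operatorname{sp}(z)$ contains $K^\times$. This contradicts Step 3.

We may therefore choose $b_0\in K\setminus\operatorname{sp}(x)$, so that $z=1/(x-b_0)\in R$. Suppose that $|\operatorname{sp}(x)|\ge N+r$. By (5) there are distinct $b_1,\dots,b_N\in\operatorname{sp}(z)$ with $1/(z-b_i)\in D$ for all $i$.

Let $g(t)=\prod_i(t-b_i)$. Let $f\in K[t]$ have degree less than $N$ and satisfy $f(b_i)=a_i$. By partial fractions, $f(z)/g(z)$ and $1/g(z)$ lie in $D$. Choose $\eta\in K^\times$ that multiplies both into $\mathfrak m_M$, and put
$$y=\frac{\eta f(z)}{\eta+g(z)}=\frac{\eta f(z)/g(z)}{1+\eta/g(z)}.$$
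Since $K\prec M$, the element $z$ is transcendental over $K$. So $y$ is well defined. Also $y\notin K$, because $f\ne0$ and $\deg f<\deg g$. The second expression shows that $y\in\mathfrak m_M$.

The polynomial $\eta f-a_i(\eta+g)$ vanishes at $b_i$, and $z\in R$. Hence
$$(y-a_i)(\eta+g(z))\in(z-b_i)R.$$
If $1/(y-a_i)\in R$, then $\eta+g(z)\in(z-b_i)R$, and so $\eta\in(z-b_i)R$. This is impossible because $b_i\in\operatorname{sp}(z)$. Thus every $a_i$ lies in $\operatorname{sp}(y)$, contrary to Step 3. ∎

Lemma 4.2 and Propositions 4.3 and 4.4 prove Theorem C.

## 5. Proof of Theorem A and the Corollary

Let $K$ be an infinite field satisfying (B), with no nontrivial valuation definable in the language of rings.

These hypotheses pass to every finite separable $L/K$. Indeed, $L$ is interpretable in $K$, so a nontrivial definable valuation on $L$ would restrict to a nontrivial definable valuation on $K$. The absence of such valuations also passes to elementary extensions, since "$\varphi(x,b)$ defines a nontrivial valuation ring" is a first-order condition on $b$.

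**Lemma 5.1.** *Let $K^{\times n}\le T\le K^\times$, with $n$ invertible in $K$. Suppose that $T$ is the radical of a Steinberg symbol, or that $x-y\in T$ is NIP. Then $T$ contains every element of $K^\times$ that is positive in all orderings. In particular, $T=K^\times$ if $K$ has no ordering.*

*Proof.* By (B), $T$ has finite index. We may assume that it is proper. Take $M$ as in Theorem C.

By (F1), there are pairwise independent nontrivial valuations $w_1,\dots,w_m$ on $M$, and $w_j$-open subgroups $U_j\le M^\times$, such that $\bigcap_jU_j\subseteq T_M$. Put $T_j=M^{\times n}U_j$.

We have $\bigcap_jT_j\subseteq T_M$. Indeed, suppose that $x\in y_j^nU_j$ for each $j$. Approximation gives $y\in\bigcap_jy_jU_j$. Then $x/y^n\in\bigcap_jU_j$, so $x\in T_M$.

Each $T_j$ is a finite union of cosets of $M^{\times n}$, so it is definable in the pure field $M$. It is also $w_j$-open. By Proposition 3.2, it is either $M^\times$ or the set of positive elements of an ordering. Intersecting with $K$ proves the lemma. ∎

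**Proof of A(1).** Suppose that a nontrivial valuation on $K$ has a henselization $K^h$ which is neither separably closed nor real closed. By (F2), there are a finite separable extension $E/K^h(\sqrt{-1})$ and an element $u\in E^\times$ such that one of the following holds:

* $u\notin E^{\times p}$ for some prime $p\ne\operatorname{char}K$;
* $\operatorname{char}K>0$ and $u\notin\wp(E)$.

The field $L=K(u,\sqrt{-1})\subseteq E$ is finite and separable over $K$, and has no ordering. Give it the nontrivial valuation induced by the henselian valuation of $E$.

In the first case, consider $L^\times\cap E^{\times p}$. In the second, consider $L\cap\wp(E)$. This subgroup is open by Hensel's lemma, and proper because it omits $u$. It contains $L^{\times p}$ or $\wp(L)$ respectively, so it is definable by (B). Proposition 3.2 or 3.1 now gives a nontrivial definable valuation on $L$, a contradiction. ∎

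**Proof of A(2).** Let $G$ be the absolute Galois group of $K(\sqrt{-1})$. If $p=\operatorname{char}K$, then $\operatorname{cd}_pG\le1$ always holds [Se, II.2.2]. So let $p\neq\operatorname{char}K$ be prime.

Let $L/K(\sqrt{-1})$ be finite separable, with $\mu_p\subseteq L$. The cup product
$$L^\times\times L^\times\to H^2(L,\mu_p^{\otimes2})\cong H^2(L,\mathbb Z/p)$$
is a Steinberg symbol whose radical contains $L^{\times p}$. By Lemma 5.1 applied to $L$, it vanishes identically. Its values generate the target by the Merkurjev–Suslin theorem [MS]. So $H^2(L,\mathbb Z/p)=0$.

The fixed field of a Sylow pro-$p$ subgroup $G_p$ of $G$ contains $\mu_p$, so it is a directed union of such fields $L$. Hence $H^2(G_p,\mathbb Z/p)=0$, which gives $\operatorname{cd}_pG\le1$ [Se, I.3–I.4]. The remaining assertions follow from (F4). ∎

**Proof of A(3).** The forward implication is Lemma 5.1, with $n=[K^\times:T]$.

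Conversely, if $K$ has no ordering, the condition says that $T=K^\times$, and the relation is $x\ne y$. Otherwise $K$ has characteristic zero. It has finitely many orderings $<_i$, because $K^\times/K^{\times2}$ is finite. The relation $x-y\in T$ is then a Boolean combination of equality and the relations $y<_ix$. So it is NIP. ∎

**Proof of A(4).** Every finite separable $E/K(\sqrt{-1})$ is NIP and has no ordering. By Lemma 5.1, $E^\times=E^{\times p}$ for every prime $p\ne\operatorname{char}K$. In positive characteristic, $\wp(E)=E$ by (F5). Apply (F2). ∎

For the Corollary we record the following fact. The argument is that of Pillay and Poizat [PP].

**Lemma 5.2.** *Infinite superrosy fields are bounded.*

*Proof.* Boundedness is preserved by elementary equivalence, so let $K$ be a monster model. Write $U$ for the thorn U-rank. It attains a maximum $\alpha$ on the group $K^n$ [EKP, Remark 1.20].

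Identify monic polynomials of degree $n$ with elements of $K^n$. On the separable irreducible ones, generating isomorphic extensions is a $\emptyset$-definable equivalence relation. Suppose it has infinitely many classes. Choose a class $e\notin\operatorname{acl}^{eq}(\emptyset)$, corresponding to $L=K(\theta)$.

Let $A$ be a small model containing the coefficients of the minimal polynomial of $\theta$. Identify $L$ with $K^n$ using the powers of $\theta$, and choose $b\in L$ with $U(b/A)=\alpha$. Since $L/K$ has finitely many intermediate fields, after adding $c\theta$ to $b$ for a suitable $c\in A$ we have $L=K(b)$.

The minimal polynomial $f$ of $b$ is interalgebraic with $b$ over $A$. Also $e\in\operatorname{dcl}^{eq}(f)\cap\operatorname{dcl}^{eq}(A)$, so $\operatorname{tp}(f/A)$ thorn-forks over $\emptyset$. Thus $U(f/\emptyset)>U(f/A)=\alpha$, a contradiction. ∎

**Proof of the Corollary.** (1) The absolute Galois group of an infinite superrosy field is small by Lemma 5.2. It is real projective by A(2) and (F4).

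Conversely, by (F4), a small real projective group is the absolute Galois group of a bounded PRC field. In positive characteristic that field is PAC, and we replace it by its perfect closure, which is again PAC. The resulting field is superrosy [On, Hr].

(2) An infinite superrosy NIP field is perfect, so it is algebraically closed or real closed by A(4). Such fields are bounded, perfect and PRC. Bounded perfect PRC fields are superrosy [On, Hr]. ∎

## 6. Proof of Theorem B

Part (2) follows from part (1) and Theorem A(4). For part (1), suppose that $(K,v)$ is NIP and not henselian. Fix a prime $\ell$ different from the residue characteristic.

**Reduction to two independent valuations.** Choose a finite Galois extension $L/K$ which contains $\mu_\ell$ and on which $v$ has two distinct extensions, with rings $O_1$ and $O_2$. These rings are incomparable. They are localizations at maximal ideals of the integral closure $C$ of $O_v$ in $L$, and $C$ has finitely many maximal ideals [EP, §3.2].

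The structure $(L,O_1,O_2)$ is interpretable in $(K,v)$. Indeed, $C$ consists of the roots in $L$ of monic polynomials of degree $[L:K]$ over $O_v$. Its Jacobson radical is definable. A maximal ideal $P$ equals $\{x\in C:ex\in\operatorname{Jac}(C)\}$, where $e\in C\setminus P$ lies in all the other maximal ideals.

Let $O$ be the valuation ring generated by $O_1$ and $O_2$, and let $k$ be its residue field. Then $O_1$ and $O_2$ induce independent nontrivial valuations $v_1$ and $v_2$ on $k$. By approximation,
$$k=\{xy:\ v_1(x)\ge0,\ v_2(y)\ge0\}. \tag{6}$$
The maximal ideal of $O$ lies in $O_1$, so (6) lifts to $O=\{xy:x\in O_1,\ y\in O_2\}$. Hence $O$ is definable, and $(k,v_1,v_2)$ is NIP.

The group $O^\times/O^{\times\ell}$ embeds in the finite group $L^\times/L^{\times\ell}$ and surjects onto $k^\times/k^{\times\ell}$. So $k^\times/k^{\times\ell}$ is finite. Moreover, $k$ contains a primitive $\ell$-th root of unity $\zeta$, and $\mu_\ell$ injects into the residue fields of $v_1$ and $v_2$.

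**A subgroup of finite index.** Let $\mathfrak m$ be the intersection of the maximal ideals of $v_1$ and $v_2$. Put $H=1+\mathfrak m$ and $T=H^\ell$.

The quotient $H/(H\cap k^{\times\ell})$ is finite. Let $Z=\{z\in k^\times:z^\ell\in H\}$. The two residue maps embed $Z/H$ in $\mu_\ell\times\mu_\ell$. The $\ell$-th power map sends $Z/H$ onto $(H\cap k^{\times\ell})/T$. So $T$ has finite index in $H$.

**The contradiction.** The group $T$ is definable in the NIP structure $(k,v_1,v_2)$. Apply Proposition 4.4 and Lemma 4.2 with $r=2$. In a $|k|^+$-saturated elementary extension $M$, the group $T_M$ is open for the topology generated by finitely many nontrivial valuations.

By (6), $v_1$ and $v_2$ remain independent on $M$. Add them to this finite list. Then keep one valuation from each dependence class, retaining $v_1$ and $v_2$.

By approximation, choose $z\in M$ close to $\zeta$ for $v_1$, and close to $1$ for every other valuation in the list. If the approximation is close enough, then $z^\ell\in T_M$. So $z^\ell=h^\ell$ for some $h\in H_M$.

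Now $z/h\in\mu_\ell$. Its $v_2$-residue is $1$, so $z/h=1$. Its $v_1$-residue is that of $\zeta$, so $z/h=\zeta$. This is a contradiction. ∎

## References

[BS] V. Bergelson, D. Shapiro, *Multiplicative subgroups of finite index in a ring*, Proc. Amer. Math. Soc. 116 (1992).

[DHK] K. Dupont, A. Hasson, S. Kuhlmann, *Definable valuations induced by multiplicative subgroups and NIP fields*, arXiv:1704.02910.

[EKP] C. Ealy, K. Krupiński, A. Pillay, *Superrosy dependent groups having finitely satisfiable generics*, Ann. Pure Appl. Logic 151 (2008).

[EP] A. Engler, A. Prestel, *Valued Fields*, Springer, 2005.

[Ha] D. Haran, *On the cohomological dimension of Artin–Schreier structures*, J. Algebra 156 (1993).

[HJ] D. Haran, M. Jarden, *The absolute Galois group of a pseudo real closed field*, Ann. Scuola Norm. Sup. Pisa 12 (1985).

[Hr] E. Hrushovski, *Pseudo-finite fields and related structures*, Quad. Mat. 11 (2002).

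[J1] W. Johnson, *Dp-finite fields I(A): The infinitesimals*, Ann. Pure Appl. Logic 172 (2021).

[J2] W. Johnson, *Dp-finite fields VI: the dp-finite Shelah conjecture*, arXiv:2005.13989.

[KMW] E. Kaplan, A. Matthews, E. Walsberg, *Building trees in large fields*, arXiv:2607.16942.

[Ko] J. Koenigsmann, *Definable valuations*, preprint, 1994.

[Kr] K. Krupiński, *Superrosy fields and valuations*, Ann. Pure Appl. Logic 166 (2015). Numbering as in arXiv:1308.3394.

[KSW] I. Kaplan, T. Scanlon, F. Wagner, *Artin–Schreier extensions in NIP and simple fields*, Israel J. Math. 185 (2011).

[Mo1] S. Montenegro, *Pseudo real closed fields, pseudo p-adically closed fields and NTP₂*, arXiv:1411.7654.

[Mo2] S. Montenegro, *Imaginaries in bounded pseudo real closed fields*, arXiv:1411.7645.

[MS] A. Merkurjev, A. Suslin, *K-cohomology of Severi–Brauer varieties and the norm residue homomorphism*, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

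[On] A. Onshuus, *th-Forking, algebraic independence and examples of rosy theories*, arXiv:math/0306003.

[PP] A. Pillay, B. Poizat, *Corps et chirurgie*, J. Symbolic Logic 60 (1995).

[PSW] A. Pillay, T. Scanlon, F. Wagner, *Supersimple fields and division rings*, Math. Res. Lett. 5 (1998).

[PW] A. Pillay, E. Walsberg, *Galois groups of large simple fields* (with an appendix by P. Dittmann), Model Theory 2 (2023).

[Sch] C. Scheiderer, *Hasse principles and approximation theorems for homogeneous spaces over fields of virtual cohomological dimension one*, Invent. Math. 125 (1996).

[Se] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[Tu] G. Turnwald, *Multiplicative subgroups of finite index in a division ring*, Proc. Amer. Math. Soc. 120 (1994).
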